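# Nonconvergent bounded solutions of $u_t=\Delta u+f(u)$, and the sharp regularity threshold for convergence to equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct a smooth $f=f(u)$, independent of $x$, for which $u_t=\Delta u+f(u)$ on a smooth bounded domain has a bounded solution that does not converge. For $d\ge3$ the domain is the ball. The same holds for the Cahn–Hilliard equation and the Caginalp phase-field system. For all three equations, a Denjoy–Carleman class of nonlinearities forces convergence if and only if it is quasianalytic.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a smooth bounded domain and let $f=-W'$ be a smooth function on $\mathbb R$. We consider the semilinear heat (Allen–Cahn) equation, the Cahn–Hilliard equation, and the Caginalp system with latent heat $\ell\in\mathbb R$:

$$u_t=\Delta u+f(u),\qquad u|_{\partial\Omega}=0\ \text{ or }\ \partial_\nu u=0;\tag{H}$$

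$$u_t=-\Delta(\Delta u+f(u)),\qquad \partial_\nu u=\partial_\nu\Delta u=0;\tag{CH}$$

$$\vartheta_t+\ell u_t=\Delta\vartheta,\quad u_t=\Delta u+f(u)+\ell\vartheta,\qquad \vartheta|_{\partial\Omega}=0,\ \ \partial_\nu u=0.\tag{PF}$$

Each problem has a Lyapunov functional, so every bounded solution approaches the set of equilibria. Must it converge to a single equilibrium?

**Known results.** For (H) the answer is yes in the following cases:

- $d=1$ (Zelenyak [Z], Matano [M]);
- $f$ is real analytic (Simon [S]; see also Jendoubi [J]);
- the kernels of the linearizations have dimension at most one (Hale–Raugel [HR]);
- the solution is a positive Dirichlet solution in a ball (Haraux–Poláčik [HP]).

Simon's theorem was extended to (CH) in [RH] and to the Caginalp system in [AFI]. Colli, Hilhorst, Issard-Roch and Schimperna [CHIS] extended it to a class of phase-field models containing (PF). These extensions all assume analyticity.

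In the other direction, Poláčik–Rybakowski [PR] constructed nonconvergent bounded solutions of $u_t=\Delta u+f(x,u)$ on a disc, with $f\in C^k$. Poláčik–Simondon [PS] did so on arbitrary multidimensional domains, with $f\in C^\infty$; see also the survey [P]. These constructions rely on the dependence of $f$ on $x$. To my knowledge, for each of (H), (CH) and (PF) it has remained open whether a smooth $f=f(u)$ forces convergence. We show that it does not.

**New results.** A *weight* is a sequence $M=(M_k)_{k\geq 0}$ with $M_0=1$ such that $M_k/k!$ is nondecreasing and log-convex. The class $C^M$ consists of the smooth functions that locally satisfy $|D^kf|\le CA^kM_k$ for all $k$. The weight is *quasianalytic* if $\sum M_{k-1}/M_k=\infty$. The weight $k!$ gives the analytic functions. The Gevrey weights $(k!)^s$, $s>1$, are not quasianalytic. Put
$$\|g\|_M=\sup_k\|g^{(k)}\|_\infty/M_k.$$

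**Theorem A.** *Let $d\ge2$, and fix one of the problems (H), (CH), (PF) with its boundary condition. There are a smooth bounded domain $\Omega\subset\mathbb R^d$ and $\mu>0$ with the following property.*

*For every non-quasianalytic weight $M$ and every $\varepsilon>0$ there is $g\in C^\infty(\mathbb R)$, supported in $[-\varepsilon,\varepsilon]$, vanishing near $0$, with $\|g\|_M\le\varepsilon$, such that the problem with*
$$f(s)=\mu s-g(s)$$
*has a bounded global classical solution with $|u|<\varepsilon$ whose $\omega$-limit set is a nondegenerate arc of equilibria.*

*For $d\ge3$, $\Omega$ is the unit ball. For $d=2$, $\Omega$ is simply connected.*

Only the values of $f$ on $[-\varepsilon,\varepsilon]$ matter. So $W$ can be a double-well potential with exactly three critical points, all nondegenerate. In particular, the convergence theorem of [CHIS] is false if "analytic" is replaced by "$C^\infty$" or "Gevrey". For (H), the restriction $d\ge2$ is necessary by [Z, M]. We do not claim a counterexample on every domain.

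**Theorem B.** *Fix $d\ge2$, one of the three problems, and a weight $M$. The following are equivalent.*

1. *For every smooth bounded $\Omega\subset\mathbb R^d$ and every $f\in C^M$, every bounded global solution converges to an equilibrium.*
2. *$M$ is quasianalytic.*

The implication $1\Rightarrow2$ follows from Theorem A. The converse, proved in Section 7, combines Simon's method with known results on quasianalytic classes.

**Idea of the proof.** For $g=0$, an eigenspace $E$ of $-\Delta$ consists of equilibria. Suppose a solution converges to $\phi\in E$. We modify $g$ just below $\max\phi$ and just above $\min\phi$. The force this produces depends on the Hessians of $\phi$ at its extremal points. We use it to push the solution in either direction along a curve on which $\max\phi$ and $\min\phi$ are constant. Each push uses up a very short interval of values of $u$. The amplitude of the modification affects only the time the push takes, so it can be arbitrarily small. Infinitely many pushes produce a permanent oscillation.

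Working on a centre manifold follows [PR, PS]. The iteration is in the spirit of the Anosov–Katok method [AK].

## 2. Good eigenfunctions and the reduced equation

Let $\Gamma$ be a compact group of isometries of $\Omega$, and let $\mu>0$. Let $E$ be the space of $\Gamma$-invariant solutions of $-\Delta\phi=\mu\phi$ with the boundary condition imposed on $u$. Let $P$ be the $L^2$-orthogonal projection onto $E$. For $\phi\in E$ put
$$r_\pm(\phi)=\max_{\overline\Omega}(\pm\phi),\qquad I(\phi)=\phi(\overline\Omega)=[-r_-(\phi),r_+(\phi)].$$
The functions $r_\pm$ are convex.

Call $\phi$ *regular* if the following hold.

- Its global maximum points form a single finite $\Gamma$-orbit of nondegenerate critical points, and so do its global minimum points.
- These points are interior or, in the Neumann case, lie in open flat parts of $\partial\Omega$. Across such a part, all elements of $E$ extend by even reflection.

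Regularity is an open condition. Near a regular $\phi$, the extremal points $p_\pm(\phi)$ can be chosen smoothly. Hence $r_\pm$ and
$$a_\pm(\phi)=|\det D^2\phi(p_\pm(\phi))|^{-1/2}$$
are smooth positive functions there, and $dr_\pm(\psi)=\pm\psi(p_\pm)$.

**Definition.** A regular $\phi_0\in E$ is *good* if $\dim E=3$, the differentials $dr_+,dr_-$ are independent at $\phi_0$, and
$$da_+(\psi)\,da_-(\psi)<0\tag{1}$$
at $\phi_0$, where $\psi$ spans $\ker dr_+\cap\ker dr_-$.

Section 6 produces good eigenfunctions on the domains of Theorem A. In Sections 2–5 we prove the conclusion of Theorem A on any smooth bounded domain that has one.

**Lemma 1.** *There are a symmetric positive definite operator $\Lambda$ on $E$ and constants $\varepsilon_0,C>0$ with the following properties. For each smooth $g$ with $\|g\|_{C^2(\mathbb R)}<\varepsilon_0$ there is a Lipschitz map $w_g:E\to C(\overline\Omega)$ such that:*

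(i) *Every solution $\xi(t)\in E$ of*
$$\dot\xi=-\Lambda Pg(u),\qquad u=\xi+w_g(\xi),\tag{2}$$
*gives a classical solution $u$ of the problem with $f(s)=\mu s-g(s)$, with bounded $\vartheta$ in case (PF). For fixed $\xi(0)$ it depends continuously on $g$ in the sup norm, locally uniformly in $t$.*

(ii) *If $v\in E\setminus\{0\}$ and $g=0$ on $I(v)$, then for every admissible $\tilde g$ and every $\xi\in E$,*
$$\|w_{\tilde g}(\xi)\|_\infty\le C\big(|\xi-v|^2+\|\tilde g-g\|_\infty\big).$$

(iii) *If $\|g(u(t))\|_\infty\to0$ as $t\to\infty$, then $w_g(\xi(t))\to0$. In case (PF), also $\vartheta(t)\to0$.*

*Proof.* This is the Lyapunov–Perron construction; see [He] for the semigroup facts used. Work with $\Gamma$-invariant functions in $L^p$, $p>d$, and put $A=-\Delta-\mu$. Each problem has the form
$$\dot z=\mathcal Lz-Jg(u),\qquad u=Sz.$$
We list the operators, together with a projection $\Pi$ onto $\ker\mathcal L$.

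For (H), take $z=u$, $\mathcal L=-A$, $J=\mathrm{id}$, $\Pi=P$ and $\Lambda=\mathrm{id}$.

For (CH), work with functions of mean zero. Take $z=(-\Delta)^{-1}u$, $\mathcal L=\Delta A$, $\Pi=P$ and $\Lambda=\mu\,\mathrm{id}$, and let $J$ subtract the mean.

For (PF), let $B=-\Delta$ with Dirichlet conditions. Take $z=(u,\vartheta)$, $Jk=(k,-\ell k)$ and
$$\mathcal Lz=(-Au+\ell\vartheta,\ -B\vartheta+\ell Au-\ell^2\vartheta),$$
$$\Lambda=(\mathrm{id}+\ell^2PB^{-1}|_E)^{-1},\qquad \Pi z=\big(\Lambda P[u+\ell B^{-1}(\vartheta+\ell u)],\,0\big).$$
This $\mathcal L$ is a bounded perturbation of a triangular generator of an analytic semigroup. Suppose $\mathcal Lz=i\omega z$ with $\omega$ real. Testing the two equations of (PF) with $\vartheta$ and $i\omega u$ gives $\omega^2\|u\|_2^2+\|\nabla\vartheta\|_2^2=0$. So the only eigenvalue on the imaginary axis is $0$, and $\ker\mathcal L=E\times\{0\}$.

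In all three cases, $\mathcal L$ generates an analytic semigroup, has compact resolvent, and has no nonzero imaginary eigenvalue. The operator $S$ maps $\ker\mathcal L$ isomorphically onto $E$. Moreover
$$\Pi\mathcal L=0,\qquad S\Pi J=\Lambda P,\qquad \|Sz\|_\infty\le C\|z\|^{1/4}\|z\|_{D(\mathcal L)}^{3/4}.$$
Thus $\mathcal L$ is hyperbolic on $\ker\Pi$. Let $G(t)$ be its Green function there, extended by zero on $\ker\mathcal L$. For some $\beta>0$, the kernel $K(t)=SG(t)J$ satisfies
$$\|K(t)\|_{C(\overline\Omega)\to C(\overline\Omega)}\le C(1+|t|^{-3/4})e^{-3\beta|t|}.$$

For $\xi_0\in E$ consider
$$u(t)=\Big[\xi_0-\int_0^t\Lambda Pg(u(s))\,ds\Big]-\int_{\mathbb R}K(t-s)g(u(s))\,ds.\tag{3}$$
For small $\varepsilon_0$, the right side is a uniform contraction in the norm $\sup_te^{-\beta|t|}\|u(t)\|_\infty$. Its fixed point is Lipschitz in $(\xi_0,g)\in E\times L^\infty$.

Put $w_g(\xi_0)=u(0)-\xi_0$, and let $\xi(t)$ be the bracket in (3). Uniqueness and translation invariance give $u(t)=\xi(t)+w_g(\xi(t))$. The function
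$$z(t)=(S|_{\ker\mathcal L})^{-1}\xi(t)-\int_{\mathbb R}G(t-s)Jg(u(s))\,ds$$
is a mild, hence classical, solution with $Sz=u$. In case (PF), $\vartheta$ is a component of the integral term, and its kernel obeys the same bound as $K$. This proves (i) and (iii).

In (ii), the fixed point for $(v,g)$ is the constant $v$. Since $g=g'=0$ on $I(v)$, the fixed point for $(\xi_0,g)$ satisfies
$$\|g(u(s))\|_\infty\le C\|u(s)-v\|_\infty^2\le C|\xi_0-v|^2e^{2\beta|s|}.$$
Insert this in (3) at $t=0$, and then use the Lipschitz dependence on $g$. ∎

From now on $E$ carries the inner product $\langle\phi,\psi\rangle=\int_\Omega(\Lambda^{-1}\phi)\psi$. The norm $|\cdot|$ and the gradient $\nabla$ on $E$ refer to it. Thus $\langle\Lambda Pk,\psi\rangle=\int_\Omega k\psi$.

## 3. One push in the limiting flow

For $h\in C^\infty(\mathbb R)$ define a function on $E$ by
$$\mathcal E_h(\phi)=\int_\Omega\int_0^{\phi(x)}h(s)\,ds\,dx,\qquad\text{so that}\qquad\nabla\mathcal E_h(\phi)=\Lambda Ph(\phi).$$
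We first study its gradient flow, which is (2) without the correction $w_g$.

Fix $M$, $\varepsilon$ and a good $\phi_0$. Multiplying $\phi_0$ by a small positive constant, we may assume that
$$0<2c_0\le r_\pm\le\varepsilon/2$$
on a small ball $U\subset E$ about $\phi_0$, for some constant $c_0$. The index $i$ always ranges over $\{+,-\}$.

Let $k=\lceil d/2\rceil$. Let $\mathcal I$ be the identity if $d$ is even, and convolution with $t_+^{-1/2}$ if $d$ is odd. For smooth $H$ vanishing on a left half-line, put $\mathcal DH=\mathcal IH^{(k+1)}$.

**Lemma 2.** *After shrinking $U$, there are numbers $0<s_i^0<\inf_Ur_i$, constants $c_i>0$ and smooth bounded functions $\gamma_i$ on $U$ with the following property. Let $H_i\in C^\infty(\mathbb R)$ vanish on $(-\infty,s_i^0]$, and suppose*
$$h(\pm s)=\pm c_\pm\mathcal DH_\pm(s)\qquad(0\le s\le\varepsilon/2).\tag{4}$$
*Then on $U$, with an implied constant independent of $H_\pm$,*
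$$\nabla\mathcal E_h=\sum_i\Big[a_iH_i'(r_i)\nabla r_i+H_i(r_i)(\nabla a_i+\gamma_i\nabla r_i)+O\Big(\int_{-\infty}^{r_i}|H_i|\Big)\Big].\tag{5}$$

*Proof.* By the layer-cake formula,
$$\mathcal E_h(\phi)=\sum_\pm c_\pm\int_0^\infty\mathcal DH_\pm(s)\,|\{\pm\phi>s\}|\,ds.$$
The two terms are treated alike, so take the sign $+$ and drop the index.

By the Morse lemma with parameters, for small $\sigma\geq 0$,
$$V(\sigma):=|\{\phi>r-\sigma\}|=\sigma^{d/2}\int_{|y|<1}\mathcal J(\phi,\sqrt\sigma\,y)\,dy.$$
Here $\mathcal J$ is smooth, and $\mathcal J(\phi,0)$ is a fixed positive multiple of $a(\phi)$. A maximum on a flat part of the boundary contributes exactly half the volume of its even extension, so the formula covers that case too.

The integral is an even smooth function of $\sqrt\sigma$, hence a smooth function of $(\phi,\sigma)$. Set $V=0$ for $\sigma<0$. Then $\mathcal IV=\sigma_+^kA(\phi,\sigma)$, with $A$ smooth and $A(\phi,0)$ again a fixed positive multiple of $a(\phi)$.

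Put $B=\partial_\sigma^k(\sigma^kA)$, and choose $c$ so that $cB(\phi,0)=a(\phi)$. If $s^0$ is close to $r(\phi_0)$ and $U$ is small, only small values of $\sigma$ are involved. Integration by parts gives
$$c\,(V*\mathcal DH)(r)=a(\phi)H(r)+c\int_{-\infty}^r\partial_\sigma B(\phi,r-s)H(s)\,ds.$$
Differentiating in $\phi$ gives (5), with $\gamma=c\,\partial_\sigma B(\phi,0)$. ∎

Normalize $\psi$ in (1) by $|\psi|=1$, and put $\theta(\phi)=\langle\phi-\phi_0,\psi\rangle$. Shrink $U$ so that $(r_+,r_-,\theta)$ are coordinates on it.

Given numbers $e_\pm>0$, let $b(\phi)$ be the orthogonal projection of $e_+\nabla a_++e_-\nabla a_-$ onto the line $\{\nabla r_+,\nabla r_-\}^\perp$. By (1), after shrinking $U$ again, for each sign $\varsigma=\pm1$ we can choose $e_\pm>0$ so that
$$-\varsigma\langle b,\psi\rangle\ge2\quad\text{on }U.\tag{6}$$
Fix $\rho>0$ so small that
$$Q=\{\phi\in U:\ |r_\pm(\phi)-r_\pm(\phi_0)|\le2\rho,\ |\theta(\phi)|\le2\rho\}$$
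is a compact coordinate cube.

Let $\mathcal H$ be the space of smooth $h$ supported in $[-\varepsilon,\varepsilon]$ with $\|h\|_M<\infty$. Say that a pair $(h,\phi)$ is *at rest* if

- $h=0$ on $I(\phi)$, and
- $sh(s)\ge0$ on a neighbourhood of $I(\phi)$.

Non-quasianalyticity is used only through the following fact. There are mollifiers $\chi\ge0$ with $\int\chi=1$ and $\|\chi\|_M<\infty$ that are supported in arbitrarily short intervals $[0,a]$. Indeed, for a summable nonincreasing sequence $l_j>0$, [Hö, Theorem 1.3.5] gives a mollifier supported in $[0,\sum l_j]$ with $|\chi^{(k)}|\le2^k/(l_0\cdots l_k)$. Take $l_0$ small and $l_j=\min(l_0,2M_{j-1}/M_j)$.

**Lemma 3.** *For every $\eta>0$ there is $\delta>0$ with the following property. For every $\phi\in Q$ and $\varsigma=\pm1$ there is $h\in\mathcal H$ such that the solution of*
$$\dot v=-\nabla\mathcal E_h(v),\qquad v(0)=\phi,$$
*stays in $U$ and converges to a point $\phi'\in U$ with $(h,\phi')$ at rest. Moreover $I(v(\tau))\subset I(\phi)$ for all $\tau\ge0$, and*
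$$\sup_{\tau\ge0}|v(\tau)-\phi|<\eta,\qquad|r_i(\phi')-r_i(\phi)|<\eta\delta,\qquad\varsigma\big(\theta(\phi')-\theta(\phi)\big)>\delta.\tag{7}$$

*Proof.* Since $Q$ is compact, it suffices to fix $\bar\phi\in Q$ and $\varsigma$, and to prove the conclusion for all $(\phi,\delta)$ close enough to $(\bar\phi,0)$. The notation $o(1)$ refers to this limit.

*Step 1: constants.* In this step all functions are evaluated at $\bar\phi$. Put
$$n_i=\nabla r_i/|\nabla r_i|,\qquad n=n_++n_-,\qquad m_i=\langle\nabla r_i,n\rangle.$$
Since $n_+$ and $n_-$ are independent, $m_i>0$. With $e_\pm$ as in (6), define $\beta_i$ by
$$\sum_ie_i(\nabla a_i+\gamma_i\nabla r_i)=b+\sum_i\beta_in_i.$$
For the rest of the proof, $b$ means $b(\bar\phi)$. Choose, in this order:

- $\alpha\in(0,1/20)$ with $8\alpha m_i<\eta$;
- $\kappa\in(0,\alpha)$ with $7\kappa|\nabla r_i|\le\alpha m_i$;
- a large $L\ge1$, specified in Step 4 and independent of $(\phi,\delta)$;
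- a smooth $q:\mathbb R\to[\alpha,\infty)$ with $q=\alpha$ on $[-\alpha,\infty)$ and $q$ a large constant on $(-\infty,-2\alpha]$.

The last constant is taken so large that
$$\pi_i(z):=\frac{q(z)-\beta_i}{a_i|\nabla r_i|}\ge2Le_i\qquad\text{for }z\le-2\alpha.$$

*Step 2: the function $h$.* Put
$$s_i(z)=r_i(\phi)+\delta m_iz,\qquad z_i(v)=\frac{r_i(v)-r_i(\phi)}{\delta m_i}.$$
We construct $H_i$ with three properties.

(a) For $-3\alpha-\kappa\le z\le1$, we have $H_i(s_i(z))=e_i+O(\delta)$ and $H_i'(s_i(z))=\pi_i(z)+O(\delta)$.

(b) $H_i'\ge LH_i\ge0$ on $(-\infty,s_i(-2\alpha)]$.

(c) The point $\sigma_i=\min\operatorname{supp}H_i$ satisfies $\sigma_i\ge s_i(-3\alpha-2\kappa)$, and $\mathcal DH_i\ge0$ near $\sigma_i$.

For $z\ge-3\alpha-\kappa$, define $H_i^0$ by $H_i^0(s_i(0))=e_i$ and $(H_i^0)'(s_i(z))=\pi_i(z)$. For small $\delta$ we have $(\log H_i^0)'>L$ where $-3\alpha-\kappa\le z\le-2\alpha$.

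Let $\sigma=s_i(-3\alpha-2\kappa)$. Extend $\log H_i^0$ smoothly to the left, with derivative greater than $L$, so that it equals $-1/(s-\sigma)$ just to the right of $\sigma$. This is possible because $-1/(s-\sigma)\to-\infty$. Put $H_i^0=0$ on $(-\infty,\sigma]$. Every fixed derivative of $e^{-1/t}$ is positive for small $t>0$, so $H_i^0$ satisfies (a)–(c).

Now put $H_i=H_i^0*\chi$, with $\chi$ a mollifier as above. Property (b) persists because $\chi\geq0$ is supported in $[0,\infty)$. Properties (a) and (c) persist if the support of $\chi$ is short enough.

Cut off $\mathcal DH_i^0$ smoothly between $\varepsilon/2$ and $3\varepsilon/4$, and convolve with $\chi$. The result belongs to $\mathcal H$, is supported in $(0,\varepsilon)$, and equals $\mathcal DH_i$ on $(-\infty,\varepsilon/2]$. This gives $h\in\mathcal H$ satisfying (4).

*Step 3: the drift.* Write $v(\delta s)=\phi+\delta\zeta(s)$. In the range of (a) we have $\int_{-\infty}^{r_i}|H_i|=O(\delta)$. By (5) and (a), the equation for $\zeta$ converges to
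$$\zeta'=-b-\sum_iq\big(\langle\nabla r_i(\bar\phi),\zeta\rangle/m_i\big)\,n_i.$$
The convergence is locally uniform on the open set where both arguments of $q$ lie in $(-3\alpha-\kappa,1)$.

The limiting equation is smooth, and its solution starting at $0$ is
$$\zeta(s)=-sb+z(s)n,\qquad\text{where }z'=-q(z),\quad z(0)=0.$$
The function $z$ reaches $-3\alpha$ at a time $s_*\in[1,3]$. The true rescaled solution converges to this one in $C^1[0,s_*]$. In particular, both $r_i(v(\tau))$ decrease on $[0,\delta s_*]$, and
$$v(\delta s_*)=\phi+\delta\big(-s_*b-3\alpha n+o(1)\big).$$

*Step 4: stopping.* Put
$$v_*=\phi+\delta\big(-s_*b-(3\alpha+3\kappa)n\big).$$
Let $\mathcal B$ be the closed ball of radius $7\kappa\delta$ about $v_*$. Since $|n|\le2$, the point $v(\delta s_*)$ lies in its interior. We have $z_i(v_*)=-3\alpha-3\kappa+o(1)$, so the choice of $\kappa$ gives
$$-8\alpha\le z_i\le-2\alpha\quad\text{on }\mathcal B.\tag{8}$$
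By (b), on $\mathcal B$ both $H_i(r_i)$ and $\int_{-\infty}^{r_i}H_i$ are at most $H_i'(r_i)/L$. So (5) becomes
$$\nabla\mathcal E_h=\sum_iH_i'(r_i)\big(a_i\nabla r_i+O(1/L)\big).$$

If $H_i'(r_i(v))\ne0$, then $z_i(v)\ge-3\alpha-2\kappa$ by (c). Convexity of $r_i$ then gives
$$\langle\nabla r_i(v),v-v_*\rangle\ge r_i(v)-r_i(v_*)\ge\tfrac12m_i\kappa\delta.$$
Since $|v-v_*|\le7\kappa\delta$, we can choose $L$, depending only on $\bar\phi$, so that on $\mathcal B$
$$\frac{d}{d\tau}|v-v_*|^2\le-c\kappa\delta\sum_iH_i'(r_i(v)),\qquad|\dot v|\le C\sum_iH_i'(r_i(v)),$$
with $c>0$. Hence $v$ stays in $\mathcal B$, has finite length, and converges to a point $\phi'\in\mathcal B$ with $H_i'(r_i(\phi'))=0$.

By (b), this forces $r_i(\phi')\le\sigma_i$. By (c) and (4), the pair $(h,\phi')$ is at rest.

Step 3 and (8) give $I(v(\tau))\subset I(\phi)$ and the second inequality in (7). The first holds because $|v-\phi|=O(\delta)$. Finally, (6) gives
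$$\varsigma(\theta(\phi')-\theta(\phi))\ge\delta(2s_*-19\alpha)>\delta.\qquad∎$$

## 4. Appending a push to a solution of the PDE

Let $\xi_g$ denote the solution of (2) with $\xi_g(0)=\phi_0$.

We shall add a very small multiple of $h$ to $g$. The difficulty is that the old force is then much stronger than the new one. The sign condition in the definition of rest ensures that the old force only pushes inward.

**Lemma 4.** *Suppose that $\|g\|_{C^2}<\varepsilon_0$, that $\xi_g(t)\to\phi\in Q$, and that $(g,\phi)$ is at rest. Let $h,v,\phi'$ be as in Lemma 3. For all $\gamma,T_0>0$ there is $T\ge T_0$ such that, for all sufficiently small $\lambda>0$, the function $\tilde g=g+\lambda h$ satisfies*
$$|\xi_{\tilde g}(t)-v(\lambda(t-T))|\le\gamma\qquad(t\ge T).$$
*Moreover, $\xi_{\tilde g}$ converges to a point $\tilde\phi$ such that $(\tilde g,\tilde\phi)$ is at rest.*

*Proof.* Write $\xi=\xi_{\tilde g}$, $w=w_{\tilde g}(\xi)$ and $u=\xi+w$.

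*A restoring inequality.* Let $y\in U$ and $0<\sigma<1$. Suppose that a function $k$ vanishes on $I(y)$, that $uk(u)\ge0$ in $\Omega$, and that $\|w\|_\infty\le c_0\sigma$. Then
$$\int_\Omega k(u)\big(\xi-(1-\sigma)y\big)\ge c_0\sigma\|k(u)\|_{L^1}.\tag{9}$$
Indeed, at a point where $k(u)>0$ we have $u>r_+(y)$. There
$$\xi-(1-\sigma)y\ge\sigma r_+(y)-c_0\sigma\ge c_0\sigma.$$
Points where $k(u)<0$ are symmetric.

*Capture near $\phi'$.* Since $I(\phi')\subset I(\phi)$, the function $\tilde g$ vanishes on $I(\phi')$. Also $s\tilde g(s)\ge0$ on an open interval $I'\supset I(\phi')$ that does not depend on $\lambda$.

Let $\sigma'$ be small, and suppose that $|\xi(t_1)-\phi'|\le\sigma'$ at some time $t_1$. Put $D=|\xi-(1-\sigma')\phi'|$. Then $D(t_1)\le C_1\sigma'$, where $C_1=1+|\phi'|$.

As long as $D\le2C_1\sigma'$, Lemma 1(ii) gives $\|w\|_\infty\le C\sigma'^2\le c_0\sigma'$, and $u$ takes its values in $I'$. By (9),
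$$\tfrac12\tfrac{d}{dt}D^2\le-c_0\sigma'\|\tilde g(u)\|_{L^1}.$$
Therefore $|\xi-\phi'|\le2C_1\sigma'$ for all $t\ge t_1$, and $\|\tilde g(u)\|_{L^1}$ is integrable in time.

Since $|\dot\xi|\le C\|\tilde g(u)\|_{L^1}$, the curve $\xi$ converges to some $\tilde\phi$. Hence $u$ converges uniformly, and its limit $u_\infty$ satisfies $\tilde g(u_\infty)=0$. Lemma 1(iii) gives $u_\infty=\tilde\phi$. As $I(\tilde\phi)\subset I'$, the pair $(\tilde g,\tilde\phi)$ is at rest.

The smallness required of $\sigma'$ does not depend on $\lambda$. Fix such a $\sigma'$ with $(2C_1+1)\sigma'\le\gamma$. Then fix $\tau_1$ such that $|v(\tau)-\phi'|\le\sigma'/2$ for $\tau\ge\tau_1$. It remains to arrange that
$$|\xi(t)-v(\lambda(t-T))|\le\sigma'/2\qquad(T\le t\le T+\tau_1/\lambda).\tag{10}$$

*Tracking $v$.* Let $\sigma>0$ be small. The constants below are independent of $\sigma$, $T$ and $\lambda$.

Choose $T\ge T_0$ with $|\xi_g(T)-\phi|<\sigma$. For all small $\lambda\le\sigma^2$ we also have $|\xi(T)-\phi|<\sigma$. Put
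$$y(t)=v(\lambda(t-T)),\qquad D=|\xi-(1-\sigma)y|.$$
Then $D(T)\le C\sigma$.

The function $g$ vanishes on $I(y)\subset I(\phi)$. As long as $D\le\sigma^{2/3}$, Lemma 1(ii) therefore gives
$$\|w\|_\infty\le C(\sigma^{4/3}+\lambda)\le c_0\sigma.$$
Also $\|u-y\|_\infty\le C(D+\sigma)$, so $ug(u)\ge0$. Applying (9) with $k=g$, we obtain
$$\begin{aligned}\tfrac12\tfrac d{dt}D^2&=-\int_\Omega g(u)\big(\xi-(1-\sigma)y\big)-\lambda\int_\Omega\big(h(u)-(1-\sigma)h(y)\big)\big(\xi-(1-\sigma)y\big)\\&\le C\lambda(D+\sigma)D.\end{aligned}$$
Gronwall's inequality gives $D\le Ce^{C\tau_1}\sigma$ up to time $T+\tau_1/\lambda$. For small $\sigma$ this is less than $\sigma^{2/3}$, so the estimate holds on the whole interval. Taking $\sigma$ smaller if necessary gives (10). ∎

## 5. The iteration

Choose $\varepsilon_1\le\varepsilon$ so that $\|g\|_M\le\varepsilon_1$ implies $\|g\|_{C^2}<\varepsilon_0$. Let
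$$0<\eta_0<\min\{\rho,\ 1/4,\ \operatorname{dist}(Q,\partial U)\}.$$
Put $\eta_k=2^{-k}\eta_0$, and let $\delta_k$ correspond to $\eta_k$ in Lemma 3.

Start with $g_0=0$. Then $\xi_{g_0}\equiv\phi_0$, and $(g_0,\phi_0)$ is at rest. We perform steps $n=1,2,\dots$, grouped into consecutive *sweeps* $k=1,2,\dots$.

At a step $n$ in sweep $k$, apply Lemmas 3 and 4 to $(g_{n-1},\phi_{n-1})$ with $\eta=\eta_k$ and $\varsigma=(-1)^k$. The inequalities (7) are strict. Taking first $\gamma$ and then $\lambda$ small, we obtain $g_n\in\mathcal H$, times $T_n\geq T_{n-1}+1$, and limits $\phi_n=\lim_{t\to\infty}\xi_{g_n}(t)$. The pair $(g_n,\phi_n)$ is at rest, and
$$\|g_n-g_{n-1}\|_M\le2^{-n}\varepsilon_1,\qquad\sup_{[0,T_n]}|\xi_{g_n}-\xi_{g_{n-1}}|\le2^{-n},\qquad\sup_{t\ge T_n}|\xi_{g_n}(t)-\phi_{n-1}|<\eta_k,$$
$$|r_i(\phi_n)-r_i(\phi_{n-1})|<\eta_k\delta_k,\qquad(-1)^k\big(\theta(\phi_n)-\theta(\phi_{n-1})\big)>\delta_k.$$
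Sweep $k$ ends as soon as $(-1)^k\theta(\phi_n)\ge\rho$.

During a sweep, $\theta(\phi_n)$ is monotone and stays in $[-2\rho,2\rho]$. So sweep $k$ has at most $4\rho/\delta_k$ steps, and the total variation of each $r_i(\phi_n)$ during it is at most $4\rho\eta_k$. Since $\sum_{k\geq1}4\rho\eta_k<\rho$, all the $\phi_n$ stay in $Q$, and the construction continues forever.

The numbers $r_i(\phi_n)$ converge to limits $r_i^\infty$. The numbers $\theta(\phi_n)$ cross $[-\rho,\rho]$ infinitely often, with steps and overshoots tending to zero. So the set of limit points of $(\phi_n)$ is the arc
$$\mathcal A=\{\phi\in Q:\ r_\pm(\phi)=r_\pm^\infty,\ |\theta(\phi)|\le\rho\}.$$

Let $g=\lim g_n$. Then $g\in\mathcal H$ and $\|g\|_M\le\varepsilon_1$. Since $g_n=0$ on $I(\phi_n)$, we have $g=0$ on $[-r_-^\infty,r_+^\infty]$. In particular, $\mathcal A$ consists of equilibria.

By Lemma 1(i), $\xi_{g_n}\to\xi_g$ locally uniformly in time. If step $n$ belongs to sweep $k$, then
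$$|\xi_g(t)-\phi_{n-1}|\le\eta_k+2^{-n}\qquad(T_n\le t\le T_{n+1}).$$
Hence the $\omega$-limit set of $\xi_g$ is $\mathcal A$.

By Lemma 1(ii), $w_g(\xi_g(t))\to0$. So the solution $u=\xi_g+w_g(\xi_g)$ also has $\omega$-limit set $\mathcal A$. In case (PF), $\vartheta\to0$ by Lemma 1(iii). After a time shift we have $|u|<\varepsilon$.

This proves Theorem A on every smooth bounded domain that has a good eigenfunction.

## 6. Existence of good eigenfunctions

### 6.1. The ball, $d\ge3$

Let $R(\varrho)$ be the solution, regular at $0$ and positive for small $\varrho>0$, of
$$R''+\frac{d-1}{\varrho}R'+qR=0,\qquad q=\mu-\frac{4(d+2)}{\varrho^2}.$$
In the Dirichlet case, choose $\mu$ so that $\varrho=1$ is the first positive zero of $R$. In the Neumann case, choose it so that $\varrho=1$ is the second positive zero of $R'$.

We have $R'>0$ as long as $q\le0$. So at the first positive critical point $\varrho_0<1$ we have $q>0$ and $R''<0$. Beyond $\varrho_0$, the quantity $R^2+R'^2/q$ is strictly decreasing. Thus $|R|$ has a unique global maximum at $\varrho_0$, and it is nondegenerate.

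For either boundary condition, eigenvalues of the ball that belong to spherical harmonics of different degrees are distinct [HS, Section 2]. (The Dirichlet case is Siegel's theorem.) So the $\mu$-eigenfunctions are the functions $R(|x|)F(x/|x|)$, with $F$ a spherical harmonic of degree four.

At an extremal point, the Hessian determinant of such a function is a fixed nonzero multiple of $F\det\operatorname{Hess}_{S^{d-1}}F$. The extremal values are stationary in the direction $\psi$. It therefore suffices to check goodness on the sphere.

Put $n=d-2$, $\kappa=6/n$ and $\Gamma=O(1)\times O(1)\times O(n)$. Write
$$X=x_1^2,\qquad Y=x_2^2,\qquad Z=x_3^2+\dots+x_d^2.$$
The $\Gamma$-invariant harmonics of degree four have the basis
$$F_0=(X-Y)(X+Y-\kappa Z),\qquad F_1=X^2-6XY+Y^2,$$
$$F_2=XY-\frac{(X+Y)Z}{n}+\frac{Z^2}{n(n+2)}.$$
We show that $F_0$ is good.

Exchanging $x_1$ and $x_2$ changes the sign of $F_0$ and fixes $F_1,F_2$. So for $\psi\in\operatorname{span}(F_1,F_2)$,
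$$\psi(p_-)=\psi(p_+),\qquad a_-(F_0+t\psi)=a_+(F_0-t\psi).$$
It is therefore enough to verify three things:

- the maxima of $F_0$ form one finite nondegenerate orbit;
- $F_1(p_+)\ne0$, which makes $dr_+$ and $dr_-$ independent;
- $da_+(\psi)\ne0$ for some $\psi\in\operatorname{span}(F_1,F_2)$ with $\psi(p_+)=0$.

On the sphere, with $s=X+Y$, we have
$$|F_0|\le s\,|s-\kappa(1-s)|\le\max\Big\{1,\frac{\kappa^2}{4(1+\kappa)}\Big\}.$$

**The case $d\ge4$.** Here $\kappa\le3$. So the maximum of $F_0$ is $1$, attained only at $X=1$. There $F_1=1$ and $F_2=0$, so we take $\psi=F_2$. Near these points,
$$F_0+tF_2=1-(2-t)Y-(2+\kappa+t/n)Z+O((Y+Z)^2).$$
The Hessian determinant is proportional to $(2-t)(2+\kappa+t/n)^n$. Its logarithmic derivative at $t=0$ is $-\frac12+\frac1{2+\kappa}\ne0$.

**The case $d=3$.** The maximum of $F_0$ is $9/7$, attained only at $(X,Y,Z)=(0,3/7,4/7)$. There $F_1=9/49$, and $\psi=20F_1+27F_2$ vanishes.

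By symmetry, for small $t$ the maximum points of $F_0+t\psi$ stay on the great circle $X=0$. On that circle,
$$F_0+t\psi=9t+BY-AY^2,\qquad A=7-56t,\quad B=6-45t.$$
At the maximum, the second derivative with respect to arclength is $-N$, where $N=4B-2B^2/A$. Thus $N(0)=96/7$ and $N'(0)=-108$.

Let $r(t)$ be the maximum value, so that $r(0)=9/7$ and $r'(0)=0$. Since $\Delta_{S^2}F=-20F$, the other eigenvalue of the Hessian is $-(20r-N)$. It equals $-12$ at $t=0$, so the maximum is nondegenerate. The derivative of the determinant $N(20r-N)$ at $t=0$ is
$$N'(20r-2N)=108\cdot12/7\ne0.$$

### 6.2. Two rectangles

Consider the rectangle $\mathcal R=(0,\pi)\times(0,\pi/\sqrt q)$, with $q=3$ or $q=7$. Use the coordinates $x=x_1$ and $y=\sqrt q\,x_2$, so that $\Delta=\partial_x^2+q\partial_y^2$. Let $\Gamma$ be generated by the central reflection of $\mathcal R$.

In each case below, the $\mu$-eigenspace has a basis of three $\Gamma$-invariant product modes $\varphi_0,\varphi_1,\varphi_2$. Their frequencies $(m_k,n_k)$ are the solutions of $m^2+qn^2=\mu$. We show that $\varphi_0+t\zeta$ is good for a suitable $\zeta\in E$ and small $t>0$.

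Near each extremal point of $\varphi_0$, the function $\varphi_0+t\zeta$ has one critical point. The absolute value of the function there is
$$1+t\,\varphi_0\zeta+\frac{t^2}2\Big(\frac{\zeta_x^2}{m_0^2}+\frac{\zeta_y^2}{n_0^2}\Big)+O(t^3),\tag{11}$$
with coefficients evaluated at the extremal point of $\varphi_0$. This expansion identifies the points $p_\pm$ near which the global extrema lie. By continuity, the remaining conditions can be checked for these two critical points at $t=0$.

The third derivatives of $\varphi_0$ vanish at $p_\pm$. If $\psi\in E$ vanishes at $p_\pm$, then $\psi_{yy}=-\psi_{xx}/q$ there. Hence
$$d\log a_\pm(\psi)=\pm\frac12\Big(\frac1{m_0^2}-\frac1{qn_0^2}\Big)\psi_{xx}(p_\pm).$$
In both cases $m_0^2\ne qn_0^2$. So (1) reduces to
$$\psi_{xx}(p_+)\,\psi_{xx}(p_-)>0.\tag{12}$$

**Dirichlet conditions.** Take $q=3$, $\mu=28$ and
$$\varphi_0=\sin4x\sin2y,\qquad\varphi_1=\sqrt2\sin5x\sin y,\qquad\varphi_2=\sqrt2\sin x\sin3y,\qquad\zeta=\varphi_1.$$
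Put $c=\cos(\pi/8)$ and $s=\sin(\pi/8)$. Modulo $\Gamma$, the extrema of $\varphi_0$ lie on $y=\pi/4$.

- At the maxima $x=\pi/8,\ 5\pi/8$, the values of $\varphi_0\zeta$ are $c,\ -s$.
- At the minima $x=3\pi/8,\ 7\pi/8$, they are $s,\ -c$.

So $p_+=(\pi/8,\pi/4)$ and $p_-=(3\pi/8,\pi/4)$. The values of $(\varphi_0,\varphi_1,\varphi_2)$ at these points are $(1,c,s)$ and $(-1,-s,c)$. These vectors are independent, and
$$\psi=-\varphi_0+(c+s)\varphi_1-(c-s)\varphi_2.$$
At zeros of $\psi$ we have $\psi_{xx}=-9(c+s)\varphi_1-15(c-s)\varphi_2$. This is negative at $p_+$. It equals $-3$ at $p_-$, because $(c+s)s=(c-s)c=1/2$. So (12) holds.

**Neumann conditions.** Take $q=7$, $\mu=64$ and
$$\varphi_0=\cos6x\cos2y,\qquad\varphi_1=\cos8x,\qquad\varphi_2=\cos x\cos3y,\qquad\zeta=\varphi_2-\varphi_1.$$
Modulo $\Gamma$, the extrema of $\varphi_0$ are as follows.

- The points $(j\pi/6,0)$, $0\le j\le6$, are maxima for even $j$ and minima for odd $j$. The values of $\varphi_0\zeta$ are $0,\ -\frac{\sqrt3+1}2,\ 1,\ 1,\ 0,\ \frac{\sqrt3-1}2,\ -2$.
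- The points $(j\pi/6,\pi/2)$, $0\le j\le3$, are minima for even $j$ and maxima for odd $j$. The values of $\varphi_0\zeta$ are $1,\ \frac12,\ -\frac12,\ -1$.

Thus $p_+=(\pi/3,0)$. The minima $(\pi/2,0)$ and $(0,\pi/2)$ tie at first order. The bracket in (11) equals $1/36$ at the former and $9/4$ at the latter. So $p_-=(0,\pi/2)$. Both $p_+$ and $p_-$ lie on open sides of $\mathcal R$.

The values of $(\varphi_0,\varphi_1,\varphi_2)$ at these points are $(1,-\frac12,\frac12)$ and $(-1,1,0)$. These vectors are independent, and $\psi=\varphi_0+\varphi_1-\varphi_2$. We find $\psi_{xx}(p_+)=-7/2$ and $\psi_{xx}(p_-)=-28$. So (12) holds.

### 6.3. A smooth planar domain

We round the corners of $\mathcal R$ while keeping the triple eigenvalue. The method is the transversality argument of Arnold and Colin de Verdière [CdV].

Fix a good eigenfunction on $\mathcal R$. Choose a segment $\Sigma$ of the side $y=0$ that avoids the corners and the extremal points. Put
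$$Q_{kl}=-\partial_\nu\varphi_k\,\partial_\nu\varphi_l\ \ \text{(Dirichlet)},\qquad Q_{kl}=\nabla\varphi_k\cdot\nabla\varphi_l-\mu\varphi_k\varphi_l\ \ \text{(Neumann)}.$$
On $y=0$, the function $Q_{kl}$ is a trigonometric polynomial of exact degree $m_k+m_l$. For both frequency sets $\{4,5,1\}$ and $\{6,8,1\}$, the six sums with $k\le l$ are distinct. So the six functions $Q_{kl}$ are linearly independent on $\Sigma$.

We can therefore choose smooth $\Gamma$-equivariant vector fields $V_1,\dots,V_6$, supported near $\Gamma\Sigma$, such that the matrices
$$\Big(\int_{\partial\mathcal R}Q_{kl}\,V_j\cdot\nu\Big)_{k,l},\qquad j=1,\dots,6,\tag{13}$$
form a basis of the symmetric $3\times3$ matrices. For small $p\in\mathbb R^6$ put $\Phi_p=\mathrm{id}+\sum p_jV_j$.

Round the corners of $\mathcal R$ smoothly and symmetrically at scale $1/n$, using a fixed profile. The rounded domain is $T_n(\mathcal R)$, where the maps $T_n$ are equivariant, uniformly bi-Lipschitz, and equal to the identity outside shrinking neighbourhoods of the corners. Put $T_\infty=\mathrm{id}$ and $\Omega_{n,p}=\Phi_pT_n(\mathcal R)$.

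Pull the eigenvalue problem on $\Omega_{n,p}$ back to $\mathcal R$. The coefficients are uniformly bounded and elliptic, and converge almost everywhere as $n\to\infty$. By the compact embedding $H^1\subset L^2$, the resolvents converge in norm, uniformly for small $p$. So for large $n$ and small $p$ there are exactly three eigenvalues near $\mu$, and their spectral projections converge.

Let $\varphi_k^{n,p}$ be the projection of $\varphi_k$, viewed as a function on $\Omega_{n,p}$. It is $\Gamma$-invariant. Define
$$S_n(p)_{kl}=\int_{\Omega_{n,p}}\big(\nabla\varphi_k^{n,p}\cdot\nabla\varphi_l^{n,p}-\mu\,\varphi_k^{n,p}\varphi_l^{n,p}\big).$$
This matrix vanishes exactly when all three eigenvalues equal $\mu$.

The maps $S_n$ are continuous and converge uniformly to the smooth map $S_\infty$, which satisfies $S_\infty(0)=0$. By Hadamard's variation formula, the partial derivatives of $S_\infty$ at $0$ are the matrices (13). So $DS_\infty(0)$ is invertible. Brouwer degree now gives $p_n\to0$ with $S_n(p_n)=0$.

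Thus $\mu$ is a triple eigenvalue of the smooth simply connected domain $\Omega_{n,p_n}$. The pulled-back eigenfunctions $\varphi_k^{n,p_n}$ converge to $\varphi_k$ uniformly on $\overline{\mathcal R}$, by the De Giorgi–Nash estimate up to the boundary. Near the extremal points the domain and the equation are unchanged, so there they converge with all derivatives. Goodness is stable under this convergence. Hence $\Omega_{n,p_n}$ has a good eigenfunction for large $n$.

This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

It remains to prove convergence when $M$ is quasianalytic and $f\in C^M$. We use two known results.

**(Q1)** The bounds $\|D^k\Phi\|\le CA^kM_k$, for maps between Banach spaces, are preserved by composition and local inversion, with new constants $C,A$. Composition follows from Faà di Bruno's formula and log-convexity. Inversion is Yamanaka's theorem [Y].

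**(Q2)** If $M$ is quasianalytic and $F$ is a $C^M$ function near $0\in\mathbb R^N$, then
$$|F(\xi)-F(0)|^{1-\zeta}\le C|\nabla F(\xi)|$$
near $0$, for some $\zeta\in(0,1/2)$. Indeed, $F$ is locally definable in a polynomially bounded o-minimal structure [RSW], and the gradient inequality holds in such structures [K].

Put $\mathcal F(u)=\int_\Omega\frac12|\nabla u|^2+W(u)$. Let $V$ be $H_0^1$ or $H^1$, according to the boundary condition. For (CH), let $V$ be the mean-zero subspace of $H^1$.

Let $\phi$ be a bounded critical point of $\mathcal F$ on $\phi+V$. We claim that for $v\in V$ small in $H^1\cap L^\infty$,
$$|\mathcal F(\phi+v)-\mathcal F(\phi)|^{1-\zeta}\le C\|\mathcal F'(\phi+v)\|_{V^*}.\tag{14}$$

Let $P_0$ be the $L^2$-projection onto the finite-dimensional kernel of $\mathcal F''(\phi)$. Put
$$\Phi(v)=\mathcal F'(\phi+v)+P_0v.$$
Then $\Phi'(0)$ is an isomorphism $V\to V^*$. For $p>d$ it is also an isomorphism $W^{2,p}\to L^p$, with the boundary and mean conditions understood.

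Since $W^{2,p}\subset L^\infty$, both $\Phi$ and $\mathcal F$ satisfy the bounds of (Q1) on $W^{2,p}$. Hence
$$F(\xi)=\mathcal F(\phi+\Phi^{-1}(\xi)),\qquad\xi\in\operatorname{ran}P_0,$$
is of class $C^M$ near $0$.

Given $v$, put $\xi=P_0v$, $v_1=\Phi^{-1}(\xi)$ and $\epsilon=\|\mathcal F'(\phi+v)\|_{V^*}$. Then
$$\Phi(v)-\Phi(v_1)=\mathcal F'(\phi+v).$$
The left side is $\Phi'(0)(v-v_1)$ plus a uniformly small potential times $v-v_1$. So $\|v-v_1\|_V\le C\epsilon$, and $\|\mathcal F'\|_{V^*}\le C\epsilon$ on the segment from $\phi+v_1$ to $\phi+v$. It follows that
$$|\nabla F(\xi)|\le C\epsilon,\qquad|\mathcal F(\phi+v)-F(\xi)|\le C\epsilon^2.$$
Together with (Q2), these estimates give (14).

We finish with Simon's argument. By parabolic smoothing, a bounded global solution is precompact in $H^1\cap C(\overline\Omega)$ for $t\ge1$. Put
$$\mathcal G(t)=\mathcal F(u)+\tfrac12\|\vartheta\|_2^2,$$
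with $\vartheta=0$ for (H) and (CH). In each problem, the energy identity reads $\dot{\mathcal G}=-D^2$, where
$$\|u_t\|_{V^*}+\|\mathcal F'(u)\|_{V^*}+\|\vartheta\|_2\le CD.$$

Choose $t_n\to\infty$ with $D(t_n)\to0$ and $u(t_n)\to\phi$. Then $\phi$ is a critical point, and $\mathcal G\downarrow\mathcal F(\phi)$. If $\mathcal G$ reaches this value, the solution is stationary from then on. Otherwise, while $u$ is near $\phi$, (14) gives $(\mathcal G-\mathcal F(\phi))^{1-\zeta}\le CD$. Therefore
$$\|u_t\|_{V^*}\le-C\frac d{dt}\big(\mathcal G-\mathcal F(\phi)\big)^\zeta.$$

So the $V^*$-length of the orbit from time $t_n$ until it leaves the neighbourhood tends to zero as $n\to\infty$. By precompactness, for large $n$ the orbit never leaves, and $u(t)\to\phi$ in $H^1\cap C(\overline\Omega)$. Then $\mathcal G\to\mathcal F(\phi)$ also gives $\vartheta\to0$. ∎

**Remark.** In [CHIS], analyticity enters only through inequality (14). So the convergence theorem of that paper holds for quasianalytic potentials. By Theorem A, it fails in every non-quasianalytic class $C^M$.
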